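\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\pvd}{pvd}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
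\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\sli}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\wt}{\widetilde}

\title[Stability spaces are Stein]{Stability spaces and their quotients by spherical twists are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18G80, 32E10, 20F36, 13F60.}

\begin{document}

\begin{abstract}
For a quiver with potential, the quotient of the space of stability conditions by the spherical twist group plays the role of the regular orbit space of a Coxeter group. We prove that this quotient is a Stein manifold for every Jacobi-finite quiver with potential. We also prove that every component of the stability space of any triangulated category is Stein, and that it has no homology in degrees $\ge n-1$ when the Grothendieck group is free of rank $n\ge2$.
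\end{abstract}
\keywords{stability conditions, Stein manifolds, spherical twists, cluster categories, braid groups}

\maketitle

%=========================================================
\section{Introduction}
%=========================================================
Let $\Delta$ be a Coxeter-Dynkin diagram with $n$ vertices. The space of regular orbits of its Coxeter group is a smooth affine variety of dimension $n$. Its fundamental group is the braid group $\Br\Delta$ \cite{Br}, and its universal cover is contractible \cite{De}. For generalized root systems, Looijenga \cite{Lo} constructed orbit spaces that are Stein manifolds.

Cluster theory attaches groups of the same kind to a quiver with potential $(Q,W)$, with Ginzburg dg algebra $\Gamma$. King-Qiu \cite{KQ} introduced the cluster braid group, which maps onto the spherical twist group $\ST\Gamma$. Han-He-Qiu \cite{HHQ} showed that the construction recovers $\Br\Delta$ for every Coxeter-Dynkin diagram. The space behind these groups is the principal component $\Stab^\circ\Gamma$ of the space of stability conditions on $\pvd\Gamma$, and the quotient $\Stab^\circ\Gamma/\ST\Gamma$ takes the place of the regular orbit space. In type $A$ it is the regular orbit space \cite{Ik}. For marked surfaces it is a moduli space of framed quadratic differentials \cite{BS,KQ,Q}. For a general quiver with potential no such model is available.

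Stability spaces were long expected to be contractible, as they are in the Dynkin case \cite{QW}. Chen-Huang-Qiu-Yu \cite{CHQY1} recently disproved this using differentials in genus one; see also \cite{CHQY2}. It is therefore natural to ask which part of the classical picture holds for all quivers with potential. Our main theorem says that the Stein property does.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $(Q,W)$ be a Jacobi-finite quiver with potential with $n$ vertices and without loops or $2$-cycles. Then $\ST\Gamma$, modulo the kernel of its action, acts freely and properly discontinuously on $\Stab^\circ\Gamma$, and
\[
\Stab^\circ\Gamma/\ST\Gamma
\]
is a Stein manifold of dimension $n$.
\end{thm}

So the invariant holomorphic functions separate orbits and provide local coordinates, as the invariant polynomials of a Coxeter group do. The quotient also has the homotopy type of a CW complex of dimension at most $n$. Before taking the quotient, no assumption on the category is needed.

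\begin{thm}[Theorems~\ref{thm:stein} and \ref{thm:homology}]\label{thm:B}
Let $\D$ be a triangulated category, and let $\Sigma$ be a connected component of the space of stability conditions on $\D$ satisfying the support property with respect to a lattice $\Lambda$ of rank $n$.
\begin{enumerate}
\item $\Sigma$ is a Stein manifold.
\item If $\Lambda=K_0(\D)$ and $n\ge2$, then every covering space of $\Sigma$ has zero homology in degrees $\ge n-1$. In particular, $\Sigma$ is contractible for $n=2$ and aspherical for $n=3$.
\end{enumerate}
\end{thm}

The closest general results that we know are Bridgeland's deformation theorem \cite{B1}, its effective form \cite{BMS,Ba} and Woolf's completeness theorem \cite{Wo}. Stability spaces of dimension two are studied in \cite{BPPW}. To our knowledge, the Stein property was previously available only where the space had been described explicitly.

The proof of Theorem~\ref{thm:A} uses two kinds of invariant plurisubharmonic functions. The first is
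\[
\vartheta(\sigma)=\sup_{E_1,\dots,E_n\text{ semistable}}\frac{|\det(E_1,\dots,E_n)|}{|Z(E_1)\cdots Z(E_n)|},
\]
which plays the role of the inverse of the discriminant and exists for every category. The second comes from the cluster category, on whose objects spherical twists act trivially. We extend Amiot's fundamental domain \cite{Am} to all bounded t-structures, so that every stability condition assigns a length to every morphism of the cluster category. These lengths are rank functions in the spirit of \cite{CL}. Our use of them is modelled on Wolpert's proof that Teichm\"uller space is Stein \cite{Wp}. The passage from bounded geometry to an exhaustion function follows a method familiar from covering spaces, cf.\ \cite{Nap}.

The paper is organized as follows. In Section~2, we give a Stein criterion for quotients of stability spaces and prove Theorem~\ref{thm:B}(1). In Section~3, we deduce the vanishing of homology. In Section~4, we construct invariant functions from the cluster category and prove Theorem~\ref{thm:A}.

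%=========================================================
\section{Plurisubharmonic functions on stability spaces}
%=========================================================

\subsection{Stability conditions and canonical charts}\

Fix a triangulated category $\D$ and a surjection $v\colon K_0(\D)\to\Lambda$ onto a lattice of rank $n\ge1$. We write $E$ or $[E]$ for $v(E)$ and put $V=\Hom(\Lambda,\CC)$. A \emph{stability condition} $\sigma=(Z_\sigma,\sli_\sigma)$ is as in \cite{B1}, with $Z_\sigma\in V$. It is always required to have the \emph{support property} \cite{KS}: for any norm on $\Lambda_\RR$, the ratio $\|E\|/|Z_\sigma(E)|$ is bounded on the (non-zero) $\sigma$-semistable objects. The map $\mathcal Z\colon\sigma\mapsto Z_\sigma$ is a local homeomorphism to $V$, and we use $Z$ as a local coordinate. We fix a connected component $\Sigma$ and abbreviate plurisubharmonic to \emph{psh}.

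\begin{thm}[{\cite[Prop.~A.5]{BMS}, \cite{Ba}}]\label{thm:bms}
Let $q$ be a quadratic form on $\Lambda_\RR$ that is negative definite on $\ker Z_\sigma$ and non-negative on $\sigma$-semistable objects. Let $U$ be the component containing $Z_\sigma$ of the set of $Z\in V$ on whose kernel $q$ is negative definite. Let $\wt U$ be the component of $\mathcal Z^{-1}(U)$ containing $\sigma$. Then $\wt U\to U$ is a covering, and $q$ is non-negative on the semistable objects of every point of $\wt U$.
\end{thm}

If the segment from $Z_\sigma$ to $Z_\sigma+w$ lifts to a path starting at $\sigma$, we denote its end point by $\sigma+w$. Two sections of $\mathcal Z$ over convex sets that agree at one point agree wherever both are defined. A Euclidean norm $\|\cdot\|$ on $\Lambda_\RR$, with orthonormal basis $(e_i)$, gives a Hermitian norm $|w|^2=\sum_i|w(e_i)|^2$ on $V$. It satisfies $|w(x)|\le|w|\,\|x\|$.

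\begin{lem}\label{lem:ball}
Suppose that $\|E\|\le|Z_\sigma(E)|$ for all $\sigma$-semistable $E$. If $|w|<1$, then $\sigma+w$ exists, and $\|E\|\le|Z_\sigma(E)|$ also holds for all $(\sigma+w)$-semistable $E$.
\end{lem}
\begin{proof}
For $0\ne x\in\ker(Z_\sigma+w)$ we have $|Z_\sigma(x)|=|w(x)|<\|x\|$. Apply Theorem~\ref{thm:bms} to $q(x)=|Z_\sigma(x)|^2-\|x\|^2$.
\end{proof}

Let $K_\sigma\subset\Lambda_\RR$ be the closed convex hull of the vectors $\pm[E]/|Z_\sigma(E)|$, for $E$ semistable. It is compact by the support property, and it has interior points because semistable classes generate $\Lambda$. Bridgeland's norm on $V$ is $N_\sigma(w)=\max_{x\in K_\sigma}|w(x)|$. By John's theorem \cite{Jo}, there is a unique centred ellipsoid of least volume containing $K_\sigma$, and it lies in $\sqrt nK_\sigma$. Let $\|\cdot\|_\sigma$ be the Euclidean norm with this unit ball, and $|\cdot|_\sigma$ the associated Hermitian norm. Then
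\begin{equation}\label{eq:john}
N_\sigma\le|\cdot|_\sigma\le aN_\sigma,\qquad a=\sqrt{2n}.
\end{equation}
Lemma~\ref{lem:ball} applies to $\|\cdot\|_\sigma$. Put $r=1/(16a^2)$ and $B_\sigma=\{\sigma+w\mid|w|_\sigma<r\}$.

\begin{lem}\label{lem:compare}
If $\tau\in B_\sigma$, then $|\cdot|_\tau\le2a|\cdot|_\sigma$ and $|\cdot|_\sigma\le2a|\cdot|_\tau$.
\end{lem}
\begin{proof}
Let $\tau=\sigma+w$ with $|w|_\sigma\le1/2$. For $\tau$-semistable $E$, Lemma~\ref{lem:ball} gives
\[
\|E\|_\sigma\le|Z_\sigma(E)|\le|Z_\tau(E)|+\tfrac12\|E\|_\sigma .
\]
Hence $N_\tau\le2|\cdot|_\sigma$, and the first inequality follows from \eqref{eq:john}. If $|w|_\sigma<r$, then $|w|_\tau<1/2$, and we may exchange $\sigma$ and $\tau$.
\end{proof}

\subsection{A Stein criterion}\

A \emph{symmetry group} of $\Sigma$ is a group $G$ of biholomorphisms of $\Sigma$ induced by autoequivalences of $\D$ that descend to $\Lambda$. The norms $|\cdot|_\sigma$ and the charts $B_\sigma$ are $G$-equivariant. Since $\Sigma$ is connected, an element $g\in G$ is determined by its action $g_*$ on $\Lambda$ and by the image of one point.

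\begin{lem}\label{lem:rho}
A symmetry group $G$ acts properly discontinuously. There are a constant $b$ and a $G$-invariant continuous function $\rho\ge0$, proper on $\Sigma/G$, such that for every $\sigma$ the function $\rho+b|Z|_\sigma^2$ is convex near $\sigma$.
\end{lem}
\begin{proof}
Suppose that $gB_\sigma=B_{g\sigma}$ meets $B_\tau$. By Lemma~\ref{lem:compare}, the norms $|\cdot|_{g\sigma}$ and $|\cdot|_\tau$ agree up to a factor $4a^2$. This leaves finitely many possibilities for $g_*\in\mathrm{GL}(\Lambda)$. Moreover $g\sigma=\tau+w$ with $|w|_\tau<r+4a^2r<1$, so $g_*$ determines $g\sigma$, and hence $g$. Thus the action is properly discontinuous.

Call $\sigma$ and $\tau$ adjacent if $\sigma\in B_\tau$ or $\tau\in B_\sigma$. Let $\rho_0$ be the distance to a fixed $G$-orbit in the resulting connected graph. Every point adjacent to a point of $B_\sigma$ lies in the compact set $\{\sigma+w\mid|w|_\sigma\le1/2\}$. By induction, each sublevel set of $\rho_0$ is relatively compact in $\Sigma/G$. Define
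\[
\rho(\sigma)=\sup_{\tau:\ \sigma\in B_\tau}\big(\rho_0(\tau)-8r^{-2}|Z_\sigma-Z_\tau|_\tau^2\big).
\]
Then $\rho_0\le\rho\le\rho_0+1$. The terms with $|Z_\sigma-Z_\tau|_\tau\ge r/2$ are at most $\rho_0(\sigma)-1$, so they can be omitted.

Fix $\sigma_0$ and put $U=\{\sigma_0+w\mid|w|_{\sigma_0}<r/(16a^2)\}$. If $\sigma\in U\cap B_\tau$ and $|Z_\sigma-Z_\tau|_\tau<r/2$, then $|\cdot|_\tau\le4a^2|\cdot|_{\sigma_0}$, and so $U\subset B_\tau$. Hence on $U$ the supremum may be taken over the fixed set $\{\tau\mid U\subset B_\tau\}$. For these $\tau$ we have $|\cdot|_\tau\le2a|\cdot|_{\sigma_0}$. With $b=32a^2/r^2$, the function $\rho+b|Z|^2_{\sigma_0}$ on $U$ is therefore a finite-valued supremum of convex functions. So it is convex and continuous.
\end{proof}

We use two classical facts. A complex manifold with a continuous strictly psh exhaustion function is Stein \cite{Gr,Na}. A Stein manifold of dimension $m$ has the homotopy type of a CW complex of dimension at most $m$ \cite{AF}.

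\begin{prop}\label{prop:criterion}
Let $G$ be a symmetry group acting freely, and let $p\ge0$ be a $G$-invariant continuous function on $\Sigma$. Suppose that for every $R>0$ there is $\varepsilon(R)>0$ such that $p-\varepsilon(R)|Z|_\sigma^2$ is psh near each $\sigma$ with $p(\sigma)<R$. Then $\Sigma/G$ is Stein.
\end{prop}
\begin{proof}
Note that $p$ is psh. We may assume that $\varepsilon$ is non-increasing. Choose a smooth convex increasing function $\kappa\ge0$ on $[-1,\infty)$ with $\kappa'(t-1)\varepsilon(t+1)\ge b+1$ for all $t\ge0$. Let $t=p(\sigma)$. Near $\sigma$, the function $\kappa(p)-\kappa'(t-1)p$ is a convex non-decreasing function of $p$, and hence is psh. It follows that $\kappa(p)+\rho-|Z|^2_\sigma$ is psh near $\sigma$. So $\kappa(p)+\rho$ descends to a continuous strictly psh exhaustion function on $\Sigma/G$.
\end{proof}

\subsection{Stability spaces as Stein manifolds}\

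For a multilinear map $\Omega\colon\Lambda_\RR^k\to\RR^m$, put
\[
\vartheta_\Omega(\sigma)=\max_{x_1,\dots,x_k\in K_\sigma}\|\Omega(x_1,\dots,x_k)\|
=\sup_{E_i\ \sigma\text{-semistable}}\frac{\|\Omega(E_1,\dots,E_k)\|}{\prod_i|Z_\sigma(E_i)|}.
\]
The set of semistable objects varies with $\sigma$. The point of the next proof is that, locally, it can be replaced by a fixed set without changing the supremum.

\begin{prop}\label{prop:psh}
The function $\vartheta_\Omega$ is continuous and psh on $\Sigma$.
\end{prop}
\begin{proof}
Fix a Euclidean norm on $\Lambda_\RR$. By Lemma~\ref{lem:ball}, every point has a convex chart $U$ and a constant $C$ such that
\begin{equation}\label{eq:unif}
|Z_\sigma|\le C,\qquad\|E\|\le C|Z_\sigma(E)|
\end{equation}
whenever $\sigma\in U$ and $E$ is semistable for some point of $U$. In particular, $\vartheta_\Omega$ is bounded on $U$, say by $C'$.

Assume first that $\|\Omega(x_1,\dots,x_k)\|\ge\eta\prod_i\|x_i\|$ for some $\eta>0$. Shrink $U$ so that $\mathcal Z(U)$ has diameter less than $c=\eta/(C'C^{k-1})$. We claim that
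\begin{equation}\label{eq:key}
\|\Omega(E_1,\dots,E_k)\|\le\vartheta_\Omega(\sigma)\prod_i|Z_\sigma(E_i)|
\end{equation}
for all $\sigma,\tau\in U$ and all $\tau$-semistable $E_1,\dots,E_k$.

We prove \eqref{eq:key} by induction on $j$, for tuples whose first $j$ entries are $\tau$-semistable and whose other entries are $\sigma$-semistable. The case $j=0$ is the definition. For the step from $j-1$ to $j$, fix the entries $E_i$ with $i\ne j$, and consider the Euclidean norm
\[
\|x\|'=\frac{\|\Omega(E_1,\dots,E_{j-1},x,E_{j+1},\dots,E_k)\|}{\vartheta_\Omega(\sigma)\prod_{i\ne j}|Z_\sigma(E_i)|}.
\]
By induction, $\|E\|'\le|Z_\sigma(E)|$ for all $\sigma$-semistable $E$. Also $\|\cdot\|'\ge c\|\cdot\|$, so $|Z_\tau-Z_\sigma|'<1$. Lemma~\ref{lem:ball} gives the same inequality for $\tau$-semistable $E$, which proves the claim.

By \eqref{eq:key}, the function $\log\vartheta_\Omega$ on $U$ is the supremum of the functions
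\[
\sigma\longmapsto\log\|\Omega(E_1,\dots,E_k)\|-\sum_i\log|Z_\sigma(E_i)|,
\]
taken over all tuples that are semistable for some $\tau\in U$. By \eqref{eq:unif}, these functions are pluriharmonic and uniformly Lipschitz. So $\log\vartheta_\Omega$, and hence $\vartheta_\Omega$, is continuous and psh.

For general $\Omega$, apply this to $\Omega_\eta=(\Omega,\ \eta\,x_1\otimes\dots\otimes x_k)$. On a chart satisfying \eqref{eq:unif} we have $\vartheta_\Omega\le\vartheta_{\Omega_\eta}\le\vartheta_\Omega+\eta C^k$. Thus $\vartheta_\Omega$ is a locally uniform limit of continuous psh functions.
\end{proof}

We write $\vartheta=\vartheta_{\det}$, where the determinant is taken in a basis of $\Lambda$. This function is invariant under every symmetry group.

\begin{thm}\label{thm:stein}
The manifold $\Sigma$ is Stein. More generally, $\Sigma/G$ is Stein for every symmetry group $G$ that acts trivially on $\Lambda$.
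\end{thm}
\begin{proof}
Such a group acts freely. Fix a Euclidean norm on $\Lambda_\RR$ and put $p=|Z|^2+\vartheta_{\id}$. By Proposition~\ref{prop:psh}, $p-|Z|^2$ is continuous and psh. If $p(\sigma)<R$, then $N_\sigma\le R|\cdot|$, and so $|\cdot|_\sigma\le aR|\cdot|$. Proposition~\ref{prop:criterion} applies with $\varepsilon(R)=(aR)^{-2}$.
\end{proof}

%=========================================================
\section{Homology of stability spaces}
%=========================================================

In this section $\Lambda=K_0(\D)$ and $n\ge2$. Recall from \cite{B1} that the universal cover of $\mathrm{GL}_2^+(\RR)$ acts on $\Sigma$. It contains a subgroup $\CC$, which acts holomorphically, lifts the scaling of central charges and contains the shift. The action of $\CC$ is free and proper. So $\PP\Sigma=\Sigma/\CC$ is a complex manifold of dimension $n-1$ with a local biholomorphism to $\PP(V)$, and the principal $\CC$-bundle $\Sigma\to\PP\Sigma$ is topologically trivial.

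Let $\R\subset\PP\Sigma$ be the preimage of the real projective space. A point of $\R$ is represented by a stability condition with integer phases. Then $\h=\sli(0)$ is a heart, well defined up to shift. It has finite length by the support property, so its simple objects form a basis of $\Lambda$. Conversely, on such a heart any choice of central charges of the simples in a half-plane gives a stability condition, depending continuously on the choice \cite{B2}. Hence each component of $\R$ is an open simplex $\R_\h$ of real dimension $n-1$, parametrized by the ratios of the masses of the simples of $\h$.

\begin{lem}\label{lem:complement}
Every covering space of $\PP\Sigma\setminus\R$ has zero homology in degrees $\ge n-1$.
\end{lem}
\begin{proof}
Fix a basis $(e_i)$ of $\Lambda$ and let $\Sigma_0\subset\Sigma$ be the smooth closed hypersurface $\sum_iZ(e_i)^2=0$. Away from the preimage of $\R$, let $P$ be the Gram matrix of $(\re Z,\im Z)$, scaled to have determinant $1$. Acting by $P^{-s/2}$, $0\le s\le1$, gives a deformation retraction onto $\Sigma_0$. So $\PP\Sigma\setminus\R$ is homotopy equivalent to $\Sigma_0/\CC$.

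By Theorem~\ref{thm:stein}, the quotient of $\Sigma_0$ by the shift $[2]$ is Stein of dimension $n-1$. It is homeomorphic to $(\Sigma_0/\CC)\times\CC^*$. Thus the product of $S^1$ with any covering space of $\Sigma_0/\CC$ has no homology in degrees $\ge n$. Now use the K\"unneth formula.
\end{proof}

\begin{lem}\label{lem:chain}
Let $\R_\h$ be a component of $\R$ and $S$ a simple object of $\h$. There is a contractible $n$-manifold with boundary $\W\subset\PP\Sigma$, closed as a subset, whose boundary consists of $\R_\h$ and of other components $\R_{\h'}$. Each $\h'$ can be chosen to contain $S[-1]$ and all simples of $\h$ other than $S$.
\end{lem}
\begin{proof}
Let $H\subset\PP(V)$ be the set of classes of central charges with $\im Z(S)\ge0$, $Z(S)\ne0$ and $Z(S')>0$ for all other simples $S'$. It is an $n$-manifold with boundary. Its interior, together with the part of its boundary where $Z(S)>0$, lifts to the stability conditions in which $S$ has phase in $[0,1)$ and the other simples have phase $0$. Let $\W$ be the component of the preimage of $H$ that contains this lift.

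The lift of the interior of $H$ is the interior of $\W$. So $\W$ maps homeomorphically onto an open subset of $H$ containing the interior, and it is contractible. The simples of $\h$ are semistable on the closure of $\W$ in $\PP\Sigma$, so their central charges do not vanish there. Hence $\W$ is closed. Its boundary is open and closed in $\R$. The part over $Z(S)>0$ is $\R_\h$. On the part over $Z(S)<0$, the object $S$ has phase $1$ and the other simples have phase $0$.
\end{proof}

\begin{thm}\label{thm:homology}
Every covering space of $\Sigma$ has zero integral homology in degrees $\ge n-1$. In particular, $\Sigma$ is contractible if $n=2$ and aspherical if $n=3$.
\end{thm}
\begin{proof}
It suffices to treat a covering space $Y$ of $\PP\Sigma$. The preimage of $\R$ is a closed submanifold of codimension $n-1$ with contractible components. By the Thom isomorphism and Lemma~\ref{lem:complement}, we have $H_k(Y)=0$ for $k\ge n$, and a class $z\in H_{n-1}(Y)$ is determined by its intersection numbers with these components.

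Suppose that $z\ne0$. Call $\h$ \emph{detected} if some lift of $\R_\h$ has non-zero intersection number with $z$. Up to shift, there are finitely many detected hearts, and there is at least one. The boundary of any lift of $\W$ has intersection number zero with $z$. So if $\h$ is detected and $S$ is any simple object of $\h$, then one of the hearts $\h'$ in Lemma~\ref{lem:chain} is detected.

Start with a detected heart $\h_0$ and non-isomorphic simples $A_0,B_0$. Given $(\h_k,A_k,B_k)$, take $S=A_k$ and let $\h_{k+1}$ be a detected heart $\h'$ as above. In $\h_{k+1}$, choose a simple subobject $A_{k+1}$ of $A_k[-1]$ and a simple quotient $B_{k+1}$ of $B_k$. They are not isomorphic, because $\Hom(B_k,A_k[-1])=0$.

Let $\sli_k$ be the slicing with $\sli_k(0)=\h_k$. Since $\h_k\subset\sli_{k+1}[0,1]$, induction and the octahedral axiom give triangles
\[
A_k[k]\to A_0\to C_k,\qquad D_k\to B_0\to B_k,
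\]
with $C_k\in\sli_k(\le k)$ and $D_k\in\sli_k(\ge0)$. Thus, for $\sli_k$, the largest phase of $A_0$ is $k$ and the smallest phase of $B_0$ is $0$. So the detected hearts $\h_k$ are pairwise distinct up to shift, a contradiction.

For $n=2$, no covering space has $H_1\neq0$, so $\Sigma$ is simply connected. For $n\le3$, the universal cover is acyclic and hence contractible.
\end{proof}

%=========================================================
\section{Orbit spaces of quivers with potential}
%=========================================================

\subsection{Cluster categories}\

Let $(Q,W)$ be a Jacobi-finite quiver with potential over an algebraically closed field, with vertices $1,\dots,n$ and without loops or $2$-cycles. Let $\Gamma=\bigoplus_i\Gamma_i$ be its complete Ginzburg dg algebra. Put $\D=\pvd\Gamma$ and $\Lambda=K_0(\D)$, and let $\C=\per\Gamma/\D$ be the \emph{cluster category}. We use the following facts from \cite{Am,KY,IY}; see also \cite[\S7]{Ke}.
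\begin{enumerate}[label=(C\arabic*)]
\item $\per\Gamma$ is Hom-finite and contains $\D$. The standard t-structure restricts to $\per\Gamma$, and $\tau_\std^{\ge k}Y\in\D$ for all $Y\in\per\Gamma$. On $\D$ it is bounded, and its heart has finite length with simples $S_1,\dots,S_n$.
\item $\Hom(D,Y)\cong\Hom(Y,D[3])^*$ for $D\in\D$ and $Y\in\per\Gamma$.
\item $\Gamma$ is a cluster tilting object of the Hom-finite $2$-Calabi-Yau category $\C$. Every object of $\C$ is isomorphic to the cone of a morphism in $\add\Gamma\subset\per\Gamma$.
\item The minimal $\add(\Gamma/\Gamma_i)$-approximations of $\Gamma_i$ give the \emph{exchange triangles}
\[
\Gamma_i\to P_i\to\Gamma_i^*\xrightarrow{f_i}\Gamma_i[1],\qquad
\Gamma_i^*\to P'_i\to\Gamma_i\xrightarrow{f'_i}\Gamma_i^*[1]
\]
in $\C$, and $\dim\Hom_\C(\Gamma_j,\Gamma_i^*[1])=\delta_{ij}$.
\end{enumerate}

Let $\Aut_\C\Gamma$ be the group of linear autoequivalences of $\per\Gamma$ that preserve $\D$ and fix the isomorphism class of each $\Gamma_i$ in $\C$. The spherical twist $T_i$ along $S_i$ fits into triangles
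\[
\mathrm{RHom}(S_i,Y)\otimes S_i\to Y\to T_iY,
\]
whose first term lies in $\D$ by (C2). So the group $\ST\Gamma=\langle T_1,\dots,T_n\rangle$ is contained in $\Aut_\C\Gamma$. It preserves the component $\Stab^\circ\Gamma$ containing the stability conditions with the standard heart, cf.\ \cite{KQ}.

\subsection{Lifting the cluster category along a heart}\

Let $\A$ be the heart of any bounded t-structure on $\D$. Since there are only finitely many $S_i$, there is an $m$ with
$\D_\std^{\le-m}\subset\D_\A^{\le0}\subset\D_\std^{\le m}$.
The t-structure extends to $\per\Gamma$, with coaisle $\D_\A^{\ge1}$ and aisle $\per_\A^{\le0}={}^\perp\D_\A^{\ge1}$. Indeed, for $Y\in\per\Gamma$, the fibre of the composite
\[
Y\to\tau_\std^{\ge1-m}Y\to\tau_\A^{\ge1}\tau_\std^{\ge1-m}Y
\]
is an extension of two objects of ${}^\perp\D_\A^{\ge1}$. The heart of the extension is still $\A$.

\begin{Def}
An object $Y\in\per\Gamma$ is \emph{$\A$-deep} if $\Hom(\D_\A^{\le1},Y)=0$. By (C2), this is equivalent to $\Hom(Y,\D_\A^{\le-2})=0$. It is \emph{$\A$-reduced} if it is $\A$-deep and lies in $\per_\A^{\le0}$.
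\end{Def}

For the standard heart, the reduced objects form Amiot's fundamental domain, and part (3) of the next lemma is proved in \cite[\S2]{Am}.

\begin{lem}\label{lem:lift}
Let $Y,Y'\in\per\Gamma$.
\begin{enumerate}
\item Suppose $Y\in\per_\A^{\le0}$. The map $\Hom(Y,Y')\to\Hom_\C(Y,Y')$ is injective if $Y'[-1]$ is deep, and bijective if $Y'$ is deep.
\item If $Y$ is deep, then $\tau_\A^{\le0}Y$ is reduced and isomorphic to $Y$ in $\C$.
\item The projection from the category of reduced objects to $\C$ is an equivalence.
\item If $Y$ and $Y'$ are reduced, then $\Hom(Y,Y'[k])=0$ for $k\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Any map from $Y$ to an object $D\in\D$ factors through $\tau_\A^{\le0}D$. A morphism that vanishes in $\C$ factors through some $D$, so it is zero when $\Hom(\D_\A^{\le0},Y')=0$. A morphism $Y\to Y'$ in $\C$ has the form $hs^{-1}$, with $h\colon N\to Y'$ and a triangle $N\xrightarrow{s}Y\to D$. Replacing $N$ by the fibre of $Y\to\tau_\A^{\le0}D$, we may assume that $D\in\D_\A^{\le0}$. If $Y'$ is deep, then $\Hom(D[-1],Y')=0$, and $h$ extends to $Y$.

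(2) Use the triangle $(\tau_\A^{\ge1}Y)[-1]\to\tau_\A^{\le0}Y\to Y$, whose first term is in $\D_\A^{\ge2}$.

(3) The projection is fully faithful by (1). Applying (C3) to $X[k]$, we see that any $X\in\C$ lifts to the cone of a morphism in $\add\Gamma[-k]$. For $k\gg0$ this cone has no non-zero maps to $\D_\A^{\le-2}\subset\D_\std^{\le m-2}$, so it is deep. Now apply (2).

(4) For $l\gg0$, the object $Y'[k]$ is an extension of an object of $\D_\A^{\le-2}$ by an object of $\per_\std^{\le-l}$. There are no non-zero maps from $Y$ to the former because $Y$ is deep, and none to the latter because $Y$ is perfect.
\end{proof}

\begin{Def}
Let $X\mapsto X_\A$ be a quasi-inverse of the equivalence in Lemma~\ref{lem:lift}(3). Define a functor $\hH_\A\colon\C\to\A$ by $\hH_\A(X)=H^0_\A(X_\A)$. For a morphism $f$ in $\C$, let $I_\A(f)$ be the image of $\hH_\A(f)$, and put
\[
c_\A(f)=[I_\A(f)]+[\hH_\A(\Cone f)]\in\Lambda .
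\]
For $Y\in\per\Gamma$, put $e_\A(Y)=-[\tau_\A^{\ge1}Y]\in\Lambda$.
\end{Def}

By Lemma~\ref{lem:lift}(2), the functor $\hH_\A$ can be computed by applying $H^0_\A$ to any deep lifts. Note that $c_\A(\id_X)=[\hH_\A(X)]$.

\begin{lem}\label{lem:euler}
Let $X\to Y\to L\xrightarrow{f}X[1]$ be a triangle in $\C$, and let $\B$ be a heart. Up to isomorphism, the triangle lifts to a triangle $\wt X\to\wt Y\to\wt L\xrightarrow{\wt f}\wt X[1]$ in $\per\Gamma$ with the following property. For every heart $\A$ with $\D_\A^{\le0}\subset\D_\B^{\le0}$, the objects $\wt X,\wt Y,\wt L,\wt X[1],\wt Y[1]$ are $\A$-deep, and
\begin{align}
[I_\A(f)]&=e_\A(\wt X)+e_\A(\wt L)-e_\A(\wt Y),\label{eq:I}\\
c_\A(f)&=e_\A(\wt X)+e_\A(\wt L)+e_\A(\wt Y[1]).\label{eq:c}
\end{align}
\end{lem}
\begin{proof}
Let $\wt X\to\wt Y$ be the $\B[-1]$-reduced lift of $X\to Y$, and let $\wt L$ be its cone. Then $\Hom(\D_\B^{\le2},\wt X\oplus\wt Y)=0$, which implies that all five objects are deep. So $I_\A(f)$ is the image of $H^0_\A(\wt f)$, and we have a finite exact sequence
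\[
0\to I_\A(f)\to H^1_\A\wt X\to H^1_\A\wt Y\to H^1_\A\wt L\to H^2_\A\wt X\to\cdots.
\]
This gives \eqref{eq:I}. Adding $e_\A(\wt Y)+e_\A(\wt Y[1])=[H^1_\A\wt Y]=[\hH_\A(Y[1])]$ gives \eqref{eq:c}.
\end{proof}

Let $\FF$ be the finite set consisting of the morphisms $f_i,f'_i$ of (C4), together with the identity morphisms of their sources, targets and cones.

\begin{prop}\label{prop:span}
For every heart $\A$, the classes $c_\A(f)$ with $f\in\FF$ span $\Lambda_\RR$.
\end{prop}
\begin{proof}
The span contains $[I_\A(f_i)]$ and $[I_\A(f'_i)]$. Put $M=(\Gamma_j)_\A$, and let $\chi$ denote the Euler pairing between $\per\Gamma$ and $\D$. It suffices to prove
\begin{equation}\label{eq:dual}
\chi\big(M,I_\A(f'_i)\big)-\chi\big(M,I_\A(f_i)\big)=\delta_{ij}.
\end{equation}

For $Y\in\per\Gamma$, consider the finite sum $\chi^+(Y)=\sum_{k\ge1}(-1)^k\dim\Hom(M,Y[k])$. For $Y\in\C$, put $\xi(Y)=\chi^+(Y_\A)$. If $\wt Y$ is a deep lift of $Y$, there is a triangle $Y_\A\to\wt Y\to\tau_\A^{\ge1}\wt Y$. Since $\Hom(M,(\tau_\A^{\ge1}\wt Y)[k])=0$ for $k\le0$, we get
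\[
\chi(M,e_\A(\wt Y))=\xi(Y)-\chi^+(\wt Y).
\]
Take a triangle and its lift as in Lemma~\ref{lem:euler}, with $\B=\A$. The long exact sequence of $\Hom(M,-)$ and Lemma~\ref{lem:lift}(1) give
\[
\chi^+(\wt Y)-\chi^+(\wt X)-\chi^+(\wt L)=\rk\Hom(M,\wt f)=\rk\Hom_\C(\Gamma_j,f).
\]
Together with \eqref{eq:I}, this yields
\[
\chi(M,I_\A(f))=\rk\Hom_\C(\Gamma_j,f)+\xi(X)+\xi(L)-\xi(Y).
\]

Apply this to the two exchange triangles. In both, $\xi(X)+\xi(L)=\xi(\Gamma_i)+\xi(\Gamma_i^*)$. Their middle terms lie in $\add\Gamma$, and $\Gamma$ is rigid in $\C$, so $\xi(Y)=0$ by Lemma~\ref{lem:lift}(1) and (4). Rigidity also shows that $\Hom_\C(\Gamma_j,f_i)$ is zero and that $\Hom_\C(\Gamma_j,f'_i)$ is surjective. The latter has rank $\delta_{ij}$ by (C4), which proves \eqref{eq:dual}.
\end{proof}

\subsection{Length functions}\

For a stability condition $\sigma$, we write $\hH_\sigma,I_\sigma,c_\sigma,e_\sigma$ for the above data of the heart $\sli_\sigma(0,1]$. Define
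\[
u_f(\sigma)=\im Z_\sigma(c_\sigma(f))\ge0 .
\]
An element $g\in\Aut_\C\Gamma$ sends $\A$-reduced objects to $g\A$-reduced objects. It sends each exchange triangle to an isomorphic one, because minimal approximations are unique. Hence
\begin{equation}\label{eq:equiv}
c_{g\sigma}(f)=g_*c_\sigma(f),\qquad u_f(g\sigma)=u_f(\sigma)\qquad(f\in\FF).
\end{equation}

\begin{prop}\label{prop:convex}
Let $f$ be a morphism in $\C$. For every sufficiently small convex chart $U$ around a stability condition $\sigma_0$, we have
\[
u_f(\sigma)=\max_{\tau\in U}\ \im Z_\sigma(c_\tau(f))\qquad(\sigma\in U).
\]
In particular, $u_f$ is locally convex, continuous and psh.
\end{prop}
\begin{proof}
Let $\B=\sli_{\sigma_0}(-\frac12,\frac12]$. Take $U$ so small that the slicings of its points are at distance less than $\frac12$ from $\sli_{\sigma_0}$. For $\sigma\in U$ we then have
\[
\D_\B^{\le-1}\subset\sli_\sigma(>0)\subset\D_\B^{\le0},\qquad\B\subset\sli_\sigma(-1,1).
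\]
So $\B\cap\sli_\sigma(>0)$ and $\B\cap\sli_\sigma(\le0)$ form a torsion pair in $\B$. The function $\im Z_\sigma$ is non-negative on the torsion class and non-positive on the torsion-free class. Let $t_\sigma$ denote the torsion radical. For a subobject $B'$ of $B\in\B$,
\[
\im Z_\sigma(B')\le\im Z_\sigma(t_\sigma B')\le\im Z_\sigma(t_\sigma B),
\]
since $B'/t_\sigma B'$ is torsion-free and $t_\sigma B/t_\sigma B'$ is torsion.

For $Y\in\per\Gamma$ and $B=H^0_\B(Y)$, we have $e_\sigma(Y)=[t_\sigma B]-[B]+e_\B(Y)$. Taking $B'=t_\tau B$ gives $\im Z_\sigma(e_\tau(Y))\le\im Z_\sigma(e_\sigma(Y))$ for all $\sigma,\tau\in U$. Now apply \eqref{eq:c}, in which all three signs are positive and the lifts do not depend on the point of $U$.
\end{proof}

The \emph{mass} $m_\sigma(A)$ of an object $A\in\D$ is the sum of the numbers $|Z_\sigma(A_j)|$ over its Harder-Narasimhan factors $A_j$. Thus $[A]\in m_\sigma(A)K_\sigma$. For $t\in\RR$, let $\sigma^t$ be the rotation of $\sigma$ with central charge $e^{-\pi\mathrm{i}t}Z_\sigma$ and heart $\sli_\sigma(t,t+1]$. Rotations are biholomorphic and commute with autoequivalences.

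\begin{lem}\label{lem:mass}
For an object $X$ and a morphism $f\colon X\to Y$ of $\C$,
\begin{gather*}
m_\sigma(\hH_\sigma X)\le u_{\id_X}(\sigma^{-1/2})+u_{\id_X}(\sigma)+u_{\id_X}(\sigma^{1/2}),\\
m_\sigma(I_\sigma(f))\le2m_\sigma(\hH_\sigma X)+m_\sigma(\hH_\sigma Y).
\end{gather*}
\end{lem}
\begin{proof}
Take a lift of $X$ that is deep for the three hearts involved, and let $E=\tau_\std^{\ge-l}$ of it, with $l\gg0$. For $t\in\{0,\pm\frac12\}$, the Harder-Narasimhan factors of $\hH_{\sigma^t}X$ are those of $E$ with phase $\phi\in(t,t+1]$. Such a factor $A$ contributes $|Z_\sigma(A)|\sin\pi(\phi-t)$ to $u_{\id_X}(\sigma^t)$. So a factor with $\phi\in(0,1]$ contributes at least $|Z_\sigma(A)|(\sin\pi\phi+|\cos\pi\phi|)\ge|Z_\sigma(A)|$ to the right-hand side of the first inequality.

Write $Z=Z_\sigma$. If $A'\subset A$ in the heart, then $-\re Z(A')\le m_\sigma(A)$. To see this, intersect with the Harder-Narasimhan filtration to reduce to semistable $A$. If the phase of $A$ is at most $\frac12$, then $\re Z(A')\ge0$. Otherwise $\re Z(A/A')\le0$. Either way the claim follows. Dually, $\re Z(A'')\le m_\sigma(A)$ for every quotient $A''$ of $A$.

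Let $I=I_\sigma(f)$, and let $I'\subset I$ be the part with phases greater than $\frac12$. Then
\[
m_\sigma(I)\le\im Z(I)+\re Z(I/I')-\re Z(I').
\]
Here $I$ and $I/I'$ are quotients of $\hH_\sigma X$, and $I'$ is a subobject of $\hH_\sigma Y$. This proves the second inequality.
\end{proof}

\subsection{Orbit spaces as Stein manifolds}\

We can now prove the main theorem, for every component and for a larger class of groups.

\begin{thm}\label{thm:main}
Let $\Sigma$ be any connected component of $\Stab\D$. Let $G$ be the symmetry group induced by a subgroup of $\Aut_\C\Gamma$ that preserves $\Sigma$. Then $G$ acts freely and properly discontinuously, and $\Sigma/G$ is a Stein manifold of dimension $n$. In particular, $\Stab^\circ\Gamma/\ST\Gamma$ is Stein.
\end{thm}
\begin{proof}
The action is properly discontinuous by Lemma~\ref{lem:rho}. If $g\sigma=\sigma$, then $g_*$ fixes the classes $c_\sigma(f)$, $f\in\FF$, by \eqref{eq:equiv}. So $g_*=\id$ by Proposition~\ref{prop:span}, and $g$ is trivial. Thus the action is free. Put
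\[
\ell=\sum_{f\in\FF}\exp u_f,\qquad
p(\sigma)=\vartheta(\sigma)+\ell(\sigma^{-1/2})+\ell(\sigma)+\ell(\sigma^{1/2}).
\]
By Propositions~\ref{prop:psh} and \ref{prop:convex} and by \eqref{eq:equiv}, all four terms of $p$ are non-negative, continuous, psh and $G$-invariant. We verify the hypothesis of Proposition~\ref{prop:criterion}.

First let $\tau$ be a point with $p(\tau)<R$. By Lemma~\ref{lem:mass}, we have $m_\tau(\hH_\tau X)\le R$ whenever $\id_X\in\FF$, and therefore
\begin{equation}\label{eq:bound}
c_\tau(f)\in4R\,K_\tau\qquad(f\in\FF).
\end{equation}
By Proposition~\ref{prop:span}, we can choose linearly independent classes $c_1,\dots,c_n$ among the $c_\tau(f)$. They are integral, so $|\det(c_1,\dots,c_n)|\ge1$. For $x=\sum_ix_ic_i\in K_\tau$, Cramer's rule and \eqref{eq:bound} give
\[
|x_i|\le|\det(c_1,\dots,c_{i-1},x,c_{i+1},\dots,c_n)|\le(4R)^{n-1}\vartheta(\tau)\le(4R)^n .
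\]
Hence
\begin{equation}\label{eq:lower}
N_\tau(w)^2\le n(4R)^{2n}\sum_{f\in\FF}|w(c_\tau(f))|^2\qquad(w\in V).
\end{equation}

Now let $p(\sigma)<R$, and choose a small convex chart $U\subset B_\sigma$ around $\sigma$ on which $p<R$. By Proposition~\ref{prop:convex}, on $U$ we have
\[
\ell=\max_{\tau\in U}\ell_\tau,\qquad\ell_\tau(Z)=\sum_{f\in\FF}\exp\big(\im Z(c_\tau(f))\big).
\]
For $\tau\in U$ and $Z\in\mathcal Z(U)$, the inequality $u_f(\tau)\ge0$ and \eqref{eq:bound} give
\[
\im Z(c_\tau(f))\ge-4R\,N_\tau(Z-Z_\tau)\ge-1,
\]
once $U$ is small enough, by Lemma~\ref{lem:compare}. So on $U$ the Levi form of $\ell_\tau$ at a vector $w$ is at least $\frac1{4e}\sum_f|w(c_\tau(f))|^2$. By \eqref{eq:lower}, \eqref{eq:john} and Lemma~\ref{lem:compare}, this is at least $\varepsilon(R)|w|_\sigma^2$, where $\varepsilon(R)>0$ depends only on $n$ and $R$. Thus $\ell-\varepsilon(R)|Z|^2_\sigma$ is a continuous supremum of psh functions on $U$, and so it is psh. The same then holds for $p-\varepsilon(R)|Z|^2_\sigma$, and Proposition~\ref{prop:criterion} completes the proof.
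\end{proof}

\begin{cor}
In the situation of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item The $G$-invariant holomorphic functions on $\Sigma$ separate orbits and give local coordinates at every point.
\item $\Sigma/G$ is homotopy equivalent to a CW complex of dimension at most $n$. If $\Sigma$ is contractible, then $G$ has cohomological dimension at most $n$.
\item If $n=2$ or $3$, then $\Sigma/G$ is a $K(\pi,1)$.
\end{enumerate}
\end{cor}
\begin{proof}
Parts (1) and (2) follow from the Stein property. Part (3) follows from Theorem~\ref{thm:homology}, since $\Sigma\to\Sigma/G$ is a covering.
\end{proof}

\begin{Ex}
Let $Q$ be of type $A_1$ and put $z=Z(S_1)$. Then $\Stab^\circ\Gamma\cong\CC$ and $T_1=[-2]$, so the orbit space is $\CC^*$ with coordinate $z$. Here $\Gamma_1^*=\Gamma[1]$, and $f_1,f'_1$ are isomorphisms. The functions used above are
\[
\vartheta=1/|z|,\qquad u_{f'_1}=\max(\im z,0),\qquad u_{f_1}=\max(-\im z,0).
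\]
The first is proper towards the discriminant $z=0$. The other two, with their rotations, are proper towards infinity. For $n$ isolated vertices the orbit space is $(\CC^*)^n$, so the dimension bound in the corollary is attained.
\end{Ex}

\begin{remark}
Theorem~\ref{thm:main} applies to all subgroups of $\ST\Gamma$. This includes the subgroups generated by the products $\prod_{i\in f^{-1}(\mathbf i)}T_i$ for a weighted folding $f$, through which the cluster braid groups of \cite{HHQ} act. For a non-degenerate potential, the skeleton of \cite{KQ} gives a homomorphism from the cluster braid group to the fundamental group of the Stein manifold $\Stab^\circ\Gamma/\ST\Gamma$. We do not determine here when it is an isomorphism, nor whether Theorem~\ref{thm:main} holds without Jacobi-finiteness.
\end{remark}

\end{document}
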